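\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\length}{length}
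\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Irrationality exponents of ratios of elliptic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\QQ$ without complex multiplication, and let $\tau$ be its period ratio, normalized to have real part $0$ or $1/2$. Using differentiation of sections, intersection theory and an interpolation determinant, we prove that the irrationality exponent of $\operatorname{Im}\tau$ is at most $4$. The earlier bounds, due to David--Hirata-Kohno \cite{DH09} and Gaudron \cite{G05}, depend on the curve. The same exponent holds for the ratio of two periods of the first kind, along one cycle, on any abelian surface over $\QQ$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$, and write $E(\CC)\simeq\CC/(\ZZ+\ZZ\tau)$ with $\operatorname{Im}\tau>0$ and $\operatorname{Re}\tau\in\{0,1/2\}$. By Schneider's theorem \cite{S37}, $\tau$ is transcendental unless $E$ has complex multiplication. A good rational approximation to $\operatorname{Im}\tau$ gives a curve with complex multiplication that is unusually close to $E$, and one would like to know how close this can be.

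Recall that the \emph{irrationality exponent} $\mu(\xi)$ of a real irrational number $\xi$ is the supremum of those $\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many rational solutions. It is always at least $2$, and it equals $2$ for almost all $\xi$. Periods are believed to behave in this respect like almost all numbers; see \cite{L78} and \cite{W04} for conjectures of this kind. For period ratios the expectation reads as follows.

\begin{conjecture}\label{conj:two}
If $E/\QQ$ has no complex multiplication, then $\mu(\operatorname{Im}\tau)=2$.
\end{conjecture}

The known results come from the theory of linear forms in elliptic logarithms. The measures of Masser \cite{M75}, Philippon--Waldschmidt \cite{PW88} and Hirata-Kohno \cite{H91} are weaker than any fixed power of $q$. The finiteness of $\mu(\operatorname{Im}\tau)$ follows from the work of David--Hirata-Kohno \cite{DH09} and Gaudron \cite{G05}, \cite{G06}. Their bounds are effective, but they are very large and they grow with the height of $E$. To our knowledge it has remained open whether $\mu(\operatorname{Im}\tau)$ is bounded independently of $E$.

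For the multiplicative group much more is now known. The equality $\mu(\pi)=2$ was proved in \cite{O26}, and the method was extended to logarithms by Liu--Jiang--Zhang \cite{LJZ26} and Chudnovsky \cite{C26a}, \cite{C26b}.

Our main result answers the question of uniformity.

\begin{theorem}\label{thm:tau}
Let $K\subset\CC$ be an imaginary quadratic field, and let $\tau$ be a point of the upper half-plane with $j(\tau)\in K$. For every $\varepsilon>0$ the inequality
\[
0\ <\ \Big|\tau-\frac pq\Big|\ <\ |q|^{-4-\varepsilon}
\]
has only finitely many solutions $p,q\in\sO_K$, $q\neq0$. In particular, for every $E/\QQ$ without complex multiplication, with $\tau$ normalized as above,
\[
\mu(\operatorname{Im}\tau)\ \leq\ 4\ .
\]
\end{theorem}

This does not prove Conjecture~\ref{conj:two}. Remark~\ref{rem:four} explains why the argument stops at $4$. As in Roth's theorem, we obtain no bound for the size of the solutions.

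Theorem~\ref{thm:tau} is the case $A=E\times E$ of a statement about abelian surfaces.

\begin{theorem}\label{thm:surface}
Let $K\subset\CC$ be $\QQ$ or an imaginary quadratic field. Let $A$ be an abelian surface over $K$, let $\alpha_1,\alpha_2$ be a $K$-basis of $H^0(A,\Omega^1_A)$, and let $\gamma\in H_1(A(\CC),\ZZ)$ satisfy $\int_\gamma\alpha_1\neq0$. Put
\[
\xi\ =\ \int_\gamma\alpha_2\Big/\int_\gamma\alpha_1\ .
\]
For every $\varepsilon>0$ the inequality $0<|\xi-p/q|<|q|^{-4-\varepsilon}$ has only finitely many solutions $p,q\in\sO_K$, $q\neq0$.
\end{theorem}

It applies to several classical families of numbers.

\begin{corollary}\label{cor:examples}
Each of the following numbers is rational or has irrationality exponent at most $4$.
\begin{enumerate}
\item The ratio $\mathsf K'(k)/\mathsf K(k)$ of complete elliptic integrals, where $k^2\in\QQ\cap(0,1)$.
\item The ratio of the real periods of any two elliptic curves over $\QQ$.
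\item The number
\[
\int_a^b\frac{x\,dx}{\sqrt{|f(x)|}}\ \Big/\int_a^b\frac{dx}{\sqrt{|f(x)|}}\ ,
\]
where $a<b$ are consecutive real roots of a squarefree $f\in\QQ[x]$ of degree $5$ or $6$.
\end{enumerate}
\end{corollary}

Here is the plan of the proof. Let $z_1,z_2$ be the linear coordinates on $\operatorname{Lie}A$ with $dz_i=\alpha_i$. Suppose that $\xi_1,\ldots,\xi_m$ are very good approximations to $\xi$, with rapidly increasing heights. They define a formal surface
\[
X_k\ =\ z_2-\xi_kz_1\qquad(k=1,\ldots,m)
\]
through the origin of $A\times\mathbb A^m$. We consider jets at the origin which are long along this surface and short across it. The geometric step, Proposition~\ref{prop:nef}, shows that the corresponding weighted Seshadri constant is close to the bound imposed by the volume. For this we differentiate a section of large weighted order, and use B\'ezout's theorem to control the locus where its derivatives vanish.

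It follows that the matrix of jets has a large nonzero minor, whose entries lie in $K$. Clearing denominators bounds this minor from below. To bound it from above we replace every $\xi_k$ by $\xi$. The form $z_2-\xi z_1$ vanishes on the period of $\gamma$, so the functions that occur become periodic. Their Fourier coefficients have Gaussian decay, and too few of them are significant for the minor to be large.

\subsection*{History}
The scheme of the proof is due to \cite{O26}. From there come the use of one additive variable for each approximation, the simplex of degrees with separated weights, the proof of interpolation through an inequality for curves, the truncation of logarithms, and the grouping of rows by their transverse index. Interpolation determinants are due to Laurent \cite{La91}. The comparison of multiplicity with degree in Section~\ref{sec:loci} is the one behind Philippon's zero estimate \cite{P86} and Faltings' product theorem \cite{F91}. Nefness on a blow-up was used for Dyson's lemma by Esnault--Viehweg \cite{EV84}. We differentiate sections as in Ein--Lazarsfeld--Nakamaye \cite{ELN96}, in the form given for abelian varieties by Lozovanu \cite[\S4.2]{Loz20}. Periodic auxiliary functions are classical, see for instance \cite{PW88}. What we add is the interpolation estimate over an abelian surface, and the observation that jets at a single point suffice once the rows are expanded in Fourier series.

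\section{Notation and preparations}\label{sec:notation}

In this section and the next we work over $\CC$. Let $A$ be an abelian surface, $\cL$ a very ample line bundle on $A$, and $z_1,z_2$ linear coordinates on $\operatorname{Lie}A$. Let $m\geq2$, and let $\ell_1,\ldots,\ell_m$ be pairwise linearly independent linear forms in $z_1,z_2$. Set
\[
G\ =\ A\times\mathbb A^m,\qquad n\ =\ \dim G\ =\ m+2\ ,
\]
and denote the coordinates of $\mathbb A^m$ by $X_1,\ldots,X_m$. The vector fields
\[
\nabla_i\ =\ \frac{\partial}{\partial z_i}+\sum_{k=1}^m\frac{\partial\ell_k}{\partial z_i}\frac{\partial}{\partial X_k}\quad(i=1,2),\qquad
\partial_k\ =\ \frac{\partial}{\partial X_k}\quad(k=1,\ldots,m)
\]
are algebraic, commute with each other, and trivialize the tangent bundle of $G$. The dual frame consists of $dz_1,dz_2$ and the forms $du_k=dX_k-d\ell_k$. Near the origin, the functions $z_1,z_2$ and $u_k=X_k-\ell_k(z)$ are analytic coordinates, and our vector fields are the corresponding partial derivatives.

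Fix positive integers $R,d_0,d_1,\ldots,d_m$ with $d_0\geq3$. For $\sigma\in\NN^2$ and $b\in\NN^m$ put
\[
\wt(\sigma,b)\ =\ \frac{|\sigma|}{Rd_0}+\sum_{k=1}^m\frac{b_k}{d_k}\ ,
\]
where $|\sigma|$ is the sum of the entries. The \emph{index} $\ind_x(f)$ of a function $f$ at $x\in G$ is the least value of $\wt(\sigma,b)$ for which $\nabla^\sigma\partial^bf(x)\neq0$. It is a valuation, so it makes sense for sections of line bundles too.

Let $T\supset\mathbb A^m$ be the projective toric variety of the simplex $\{a_k\geq0,\ \sum a_k/d_k\leq1\}$, with its ample and globally generated line bundle $\sO_T(1)$. We put
\[
Y\ =\ A\times T,\qquad \cH\ =\ \cL^{d_0}\boxtimes\sO_T(1)\ .
\]
A section of $N\cH$ is a sum $\sum s_aX^a$, with $s_a\in H^0(A,\cL^{Nd_0})$ and $\sum a_k/d_k\leq N$.

The ideal
\[
\fa\ =\ \big(z_1^{Rd_0},z_2^{Rd_0},u_1^{d_1},\ldots,u_m^{d_m}\big)
\]
has finite colength in the analytic local ring at the origin, so it defines an algebraic ideal sheaf on $Y$. Its multiplicity and the degree of $Y$ are
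\begin{equation}\label{eq:volume}
e(\fa)\ =\ R^2d_0^2d_1\cdots d_m,\qquad (\cH^n)\ =\ \binom n2(\cL^2)\,\frac{e(\fa)}{R^2}\ .
\end{equation}
Let $\pi:\overline Y\to Y$ be the normalized blow-up of $\fa$, and write $\fa\cdot\sO_{\overline Y}=\sO_{\overline Y}(-\cE)$. If $\ind_0(f)\geq s$, then the Taylor expansion of $f$ shows that near the origin
\[
|f|\ =\ O\Big(\max\big\{|z_i|^{Rd_0},|u_k|^{d_k}\big\}^{s}\Big)\ .
\]
Hence, for a nonzero section $P$ of a line bundle on $Y$,
\begin{equation}\label{eq:effective}
\ind_0(P)\geq s\quad\Longrightarrow\quad \pi^*\operatorname{div}(P)-s\cE\ \text{ is effective.}
\end{equation}

Given $P\in H^0(Y,N\cH)$ and $s\geq0$, let $\sI_s(P)\subseteq\sO_G$ be the ideal generated locally by the $\nabla^\sigma\partial^bP$ with $\wt(\sigma,b)\leq s$. By the Leibniz rule it does not depend on the local trivialization. Its zero set is $\{x\mid\ind_x(P)>s\}$. The next lemma says that these derivatives can be made global at a cost independent of $s$.

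\begin{lemma}\label{lem:derivatives}
There is a subspace of $H^0(Y,(N+1)\cH)$ whose base ideal on $G$ is $\sI_s(P)$.
\end{lemma}

\begin{proof}
We argue as in \cite[Section~2]{ELN96} and \cite[\S4.2]{Loz20}. Let $\sD^j$ be the sheaf of differential operators of order at most $j$ from $\cL^{Nd_0}$ to itself. As a left $\sO_A$-module it is an iterated extension of trivial bundles. Therefore
\[
H^1(A,\cL^2\otimes\sD^j)\ =\ H^2(A,\cL\otimes\sD^j)\ =\ 0\ ,
\]
and $\cL^3\otimes\sD^j$ is globally generated by Castelnuovo--Mumford regularity.

In a local trivialization, let an operator $\sum f_\sigma(\partial/\partial z)^\sigma$ act on sections over $G$ as $\sum f_\sigma\nabla^\sigma$. This rule is a ring homomorphism which is the identity on $\sO_A$, so it is independent of the trivialization. It also preserves the bound on the degrees in $X$.

For each $b$ with $\wt(0,b)\leq s$, let $j$ be the largest integer with $j/(Rd_0)+\wt(0,b)\leq s$, and apply all global sections of $\cL^3\otimes\sD^j$ to $\partial^bP$. We get sections of $\cL^{Nd_0+3}\boxtimes\sO_T(N)$ which together generate $\sI_s(P)$. It remains to multiply them by the sections of the globally generated bundle $\cL^{d_0-3}\boxtimes\sO_T(1)$.
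\end{proof}

\section{Loci of large index and a weighted Seshadri constant}\label{sec:loci}

This section contains the geometric part of the proof. Fix numbers $0<\theta<\theta'<1$ with $\theta$ rational, and put
\[
\eta\ =\ \frac{\theta'-\theta}{n},\qquad C_r\ =\ r!\,\Big(\frac2\eta\Big)^r\binom n2(\cL^2)\quad(1\leq r\leq n)\ .
\]

\begin{proposition}\label{prop:nef}
Suppose that
\begin{equation}\label{eq:hyp}
C_2\ <\ R\ \leq\ \theta'^{-n/2}\qquad\text{and}\qquad d_{k-1}\ >\ C_nd_k\quad(k=1,\ldots,m)\ .
\end{equation}
Then $\pi^*\cH-\theta\cE$ is nef.
\end{proposition}

\begin{remark}
The conditions \eqref{eq:hyp} do not involve the forms $\ell_k$. This matters because later both $\ell_k$ and $d_k$ are determined by the approximations. For fixed $\theta,\theta'$ the number $C_2$ is polynomial in $n$, so the first condition can be met once $n$ is large.
\end{remark}

The main point is that a section cannot have large index along a curve which moves in the direction of $A$.

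\begin{lemma}\label{lem:loci}
Assume \eqref{eq:hyp}. Let $N\geq1$ and $0\neq P\in H^0(Y,N\cH)$. Then every irreducible curve in $\{x\in G\mid\ind_x(P)>n\eta N\}$ lies in a fibre of $G\to A$.
\end{lemma}

\begin{proof}
Put $\Sigma_j=\{x\in G\mid\ind_x(P)>j\eta N\}$. Suppose that $\Sigma_n$ contains an irreducible curve $\Gamma$ which is not in a fibre. Choose components $Z_j$ of $\Sigma_j$ with
\[
\Gamma\ \subseteq\ Z_n\ \subseteq\ \cdots\ \subseteq\ Z_0\ \subsetneq\ G\ .
\]
For reasons of dimension, $Z_j=Z_{j+1}$ for some $j$. Call this variety $Z$, let $r$ be its codimension, and let $\deg Z$ be the degree of its closure with respect to $\cH$. The closure $Z_A$ of its image in $A$ has dimension $r_0\in\{1,2\}$. Write $\sI=\sI_{j\eta N}(P)$. Since $Z$ is a component of $\Sigma_j$, the number
\[
\Lambda\ =\ \length\big(\sO_{G,Z}/\sI\sO_{G,Z}\big)
\]
is finite.

\smallskip
\noindent\emph{Step 1: a lower bound for $\Lambda$.}
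The forms $dz_1,dz_2,du_1,\ldots,du_m$ span the $\CC(Z)$-vector space $\Omega=\Omega_{\CC(Z)/\CC}$. Give $dz_i$ the size $Rd_0$ and $du_k$ the size $d_k$. For a subfamily $\cB$, let $D(\cB)$ be the product of the sizes of its members. The product of all $n$ sizes is $e(\fa)$.

Let $\cB$ be a subfamily which is a basis of $\Omega$. The vector fields $\delta_1,\ldots,\delta_r$ dual to the remaining forms span a complement to the generic tangent space of $Z$. Hence the local homomorphism
\[
\sO_{G,Z}\longrightarrow\CC(Z)[[v_1,\ldots,v_r]],\qquad f\longmapsto\sum_{\iota\in\NN^r}\frac{(\delta^\iota f)|_Z}{\iota!}\,v^\iota
\]
is an isomorphism on residue fields and on cotangent spaces. It therefore maps onto every Artinian quotient of the target.

A derivative of weight at most $\eta N$ takes $\sI$ into $\sI_{(j+1)\eta N}(P)$, which vanishes on $Z$. So the image of $\sI$ involves only monomials $v^\iota$ for which $\delta^\iota$ has weight greater than $\eta N$. The number of the other monomials is at least the volume of the simplex containing their exponents. This gives
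\begin{equation}\label{eq:lengthlower}
\Lambda\ \geq\ \frac{(\eta N)^r}{r!}\cdot\frac{e(\fa)}{D(\cB)}\ .
\end{equation}

\smallskip
\noindent\emph{Step 2: an upper bound for $\Lambda$.}
By Lemma~\ref{lem:derivatives}, $\sI$ is the base ideal on $G$ of a linear system in $|(N+1)\cH|$. We construct effective cycles $W_0=Y,W_1,\ldots,W_r$, where $W_i$ has codimension $i$ and all its components contain $Z$.

If $i<r$, no component of $W_i$ lies in the base locus, because $Z$ is a component of $\Sigma_j$. So a general member $f_{i+1}$ of the system meets $W_i$ properly. Let $W_{i+1}$ be the part of $\operatorname{div}(f_{i+1})\cdot W_i$ whose components contain $Z$. As $\cH$ is ample, $\deg W_{i+1}\leq(N+1)\deg W_i$.

The ring $\sO_{G,Z}$ is regular, so the coefficient of $Z$ in $W_r$ is the colength of $(f_1,\ldots,f_r)$. This is at least $\Lambda$. Thus
\[
\Lambda\cdot\deg Z\ \leq\ (2N)^r(\cH^n)\ .
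\]
Together with \eqref{eq:volume} and \eqref{eq:lengthlower}, we obtain for every basis $\cB$ as above
\begin{equation}\label{eq:bezout}
R^2\deg Z\ \leq\ C_r\,D(\cB)\ .
\end{equation}

\smallskip
\noindent\emph{Step 3: a lower bound for $\deg Z$.}
Go through the list $dz_1,dz_2,du_1,\ldots,du_m$ in this order, and keep a form whenever it is independent in $\Omega$ of the preceding ones. The result is a basis $\cB_0$. It consists of $r_0$ of the $dz_i$, and of the $du_k$ with $k$ in some set $S$.

We have $dX_k\equiv du_k$ modulo $dz_1,dz_2$. So the $X_k$ with $k\in S$ are algebraically independent over $\CC(Z_A)$. Multiplying monomials in these variables by sections from $A$, we see that for $N'\to\infty$ the restriction of $H^0(Y,N'\cH)$ to $Z$ has dimension at least
\[
(1+o(1))\cdot\frac{(N'd_0)^{r_0}}{r_0!}\cdot\frac{\prod_{k\in S}(N'd_k)}{|S|!}\ .
\]
Since $\dim Z=r_0+|S|$, it follows that $\deg Z\geq d_0^{r_0}\prod_{k\in S}d_k=R^{-r_0}D(\cB_0)$. Now \eqref{eq:bezout} gives
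\begin{equation}\label{eq:exchange}
R^{2-r_0}\,D(\cB_0)\ \leq\ C_r\,D(\cB)\qquad\text{for every basis }\cB\ .
\end{equation}

\smallskip
\noindent\emph{Step 4: the contradiction.}
Let $k\notin S$. If $du_k\neq0$ in $\Omega$, it is a nontrivial combination of earlier members of $\cB_0$, and can be exchanged with one of them. Every earlier member has size at least $d_{k-1}>C_nd_k$. The new basis then satisfies $C_nD(\cB)<D(\cB_0)$, against \eqref{eq:exchange}.

Therefore $dX_k=d\ell_k$ on $Z$. The right-hand side is a regular form on a smooth projective model of $Z$. So $X_k$ has no poles there and is constant. We conclude that
\[
d\ell_k|_Z\ =\ 0\qquad\text{for all }k\notin S\ .
\]
If $r_0=2$, this forces $S=\{1,\ldots,m\}$ and $Z=G$, which is false. If $r_0=1$, at most one $k$ lies outside $S$, because the $\ell_k$ are pairwise independent. Then $r\leq2$, and \eqref{eq:exchange} with $\cB=\cB_0$ gives $R\leq C_2$. This contradicts \eqref{eq:hyp}.
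\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nef}]
Let $\overline\Gamma\subset\overline Y$ be an irreducible curve. Since $-\cE$ is $\pi$-ample and $\cH$ is ample, we may assume that $\Gamma=\pi(\overline\Gamma)$ is a curve through the origin. We have to show that $(\cH\cdot\Gamma)\geq\theta(\cE\cdot\overline\Gamma)$.

Suppose first that $\Gamma\subset\{0\}\times T$. Then $u_k=X_k$ on $\Gamma$. Choose $k$ with $X_k|_\Gamma\neq0$. The section $X_k^{d_k}$ of $\cH|_\Gamma$ lies in $\fa\cdot\sO_\Gamma$, so $(\cH\cdot\Gamma)\geq(\cE\cdot\overline\Gamma)$.

Otherwise $\Gamma$ lies in no fibre over $A$. The number of pairs $(\sigma,b)$ of weight less than $\theta'N$ is asymptotic to $(\theta'N)^ne(\fa)/n!$. By \eqref{eq:volume} and \eqref{eq:hyp} we have $\theta'^ne(\fa)<(\cH^n)$. So for all large $N$ there is a nonzero $P\in H^0(Y,N\cH)$ with $\ind_0(P)\geq\theta'N$.

By Lemma~\ref{lem:loci}, the ideal $\sI_{n\eta N}(P)$ does not vanish identically on $\Gamma\cap G$. Lemma~\ref{lem:derivatives} then provides a section $Q$ of $(N+1)\cH$ with $Q|_\Gamma\neq0$ and
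\[
\ind_0(Q)\ \geq\ \theta'N-n\eta N\ =\ \theta N\ .
\]
By \eqref{eq:effective} we get $(N+1)(\cH\cdot\Gamma)\geq\theta N(\cE\cdot\overline\Gamma)$, and we let $N\to\infty$.
\end{proof}

We will use the proposition in the following form.

\begin{corollary}\label{cor:rank}
Assume \eqref{eq:hyp}. For all large $N$ with $\theta N\in\ZZ$, the sections of index at least $\theta N$ at the origin form a subspace of $H^0(Y,N\cH)$ of codimension at least
\[
\frac12\cdot\frac{(\theta N)^n}{n!}\,e(\fa)\ .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:effective}, this subspace embeds in $H^0(\overline Y,N(\pi^*\cH-\theta\cE))$. By asymptotic Riemann--Roch for nef divisors \cite[Corollary~1.4.41]{PAG}, the latter has dimension
\[
\frac{N^n}{n!}\big((\cH^n)-\theta^ne(\fa)\big)+O(N^{n-1})\ .
\]
Subtract this from $h^0(Y,N\cH)=N^n(\cH^n)/n!+O(N^{n-1})$.
\end{proof}

\section{A nonzero determinant and its denominator}\label{sec:determinant}

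We now begin the proof of Theorem~\ref{thm:surface}, and assume that its conclusion fails for some $\varepsilon$. In this section we choose the parameters, construct the determinant and bound it from below.

Fix $\nu$ with $4<\nu<4+\varepsilon$. There are then infinitely many distinct fractions $p/q$, with $|q|\to\infty$, such that
\begin{equation}\label{eq:approx}
|\xi-p/q|\ \leq\ e^{-\nu h},\qquad\text{where }h=\lceil\log|q|\rceil\ .
\end{equation}

\subsection{Local parameters and theta functions}\label{ss:data}
Take the coordinates $z_1,z_2$ with $dz_i=\alpha_i$. Let $\omega=(\omega_1,\omega_2)$ be the period of $\gamma$, so that $\xi=\omega_2/\omega_1$. The form
\[
\ell\ =\ z_2-\xi z_1
\]
satisfies $\ell(\omega)=0$.

Embed $A$ in a projective space over $K$ by a very ample bundle $\cL$, in such a way that the origin is $(1:0:\cdots:0)$. Let $x_0=1,x_1,x_2,\ldots$ be the coordinates on the affine chart around this point. Choose local parameters $t_1,t_2\in K(A)$ at the origin.

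By Eisenstein's theorem, after dividing $t_1,t_2$ by a suitable integer, all the $x_j$ lie in $\sO_K[[t_1,t_2]]$, and so do the coefficients of $\alpha_1,\alpha_2$ in the basis $dt_1,dt_2$. Euler's identity then shows that
\begin{equation}\label{eq:logs}
\text{the part of degree $d$ of the series $z_i(t)$ has coefficients in }\tfrac1d\,\sO_K\ .
\end{equation}

The embedding is given by theta functions $\vartheta_0,\vartheta_1,\ldots$ on $\CC^2$, with $x_j=\vartheta_j/\vartheta_0$. They satisfy $\log|\vartheta_j(z)|\leq O(1+|z|^2)$ and $\vartheta_j(z+\omega)=e^{g(z)}\vartheta_j(z)$, where $g$ is an affine function independent of $j$. Choose a quadratic polynomial $\psi$ with $\psi(z+\omega)-\psi(z)=g(z)$, and multiply every $\vartheta_j$ by $e^{-\psi}$ and a constant. We may thus assume that
\[
\vartheta_j(z+\omega)\ =\ \vartheta_j(z),\qquad \vartheta_0(0)\ =\ 1\ .
\]
We also use $\zeta=z_1/\omega_1$ and $\ell$ as coordinates on $\CC^2$. Translation by $\omega$ is then $(\zeta,\ell)\mapsto(\zeta+1,\ell)$. There is a constant $B_1\geq1$ with
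\begin{equation}\label{eq:growth}
\log|\vartheta_j|\ \leq\ B_1\big(1+(\operatorname{Im}\zeta)^2\big)\qquad\text{whenever }|\ell|\leq1\ .
\end{equation}

Finally, fix $0<\rho_0<1$ such that $z(t)$ is holomorphic on the closed polydisc of radius $\rho_0$, and satisfies there
\begin{equation}\label{eq:polydisc}
(|\xi|+1)|z_1|+|z_2|\ \leq\ \tfrac14,\qquad 2\pi|\zeta|\ \leq\ 1,\qquad |\vartheta_0|\ \geq\ \tfrac12\ .
\end{equation}

\subsection{Choice of parameters}\label{ss:parameters}
The choices are made in the following order.

\smallskip
\noindent\emph{The constants.} The quotient $(\theta^{3/4}-\theta)/(1-\theta)$ tends to $1/4$ as $\theta\to1$. Since $\nu>4$, there is a rational $\theta\in(0,1)$ with $\nu(\theta^{3/4}-\theta)>1-\theta$. Choose $\phi\in(\theta,\theta^{3/4})$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\varepsilon_0\ :=\ \nu(\phi-\theta)-(1+2\kappa)(1-\theta)\ >\ 0\ .
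\end{equation}
Then choose $\theta'\in(\theta,1)$ with
\begin{equation}\label{eq:thetaprime}
\phi\,\theta'^{1/4}\ <\ \theta\ .
\end{equation}
Put $\rho=\rho_0e^{-\nu/\kappa}$ and $B_2=2B_1+\log(8/\rho)$.

\smallskip
\noindent\emph{The dimension.} For $n=m+2$ set $R=\lfloor\theta'^{-n/2}\rfloor$. We fix $m\geq2$ so large that
\begin{equation}\label{eq:m}
\kappa m\geq1,\qquad R>C_2,\qquad \frac{B_2+\nu}{m}<\varepsilon_0,\qquad
\frac{24\sqrt{\nu B_1}}{\theta^2}\cdot\frac{n^2\sqrt m}{\sqrt R}\Big(\frac\phi\theta\Big)^m\leq\frac1m\ .
\end{equation}
The last condition holds for large $m$ by \eqref{eq:thetaprime}.

\smallskip
\noindent\emph{The approximations.} Put $h_0=mR$. Choose distinct solutions $\xi_k=p_k/q_k$ of \eqref{eq:approx}, for $k=1,\ldots,m$, such that the integers $h_k=\lceil\log|q_k|\rceil$ satisfy $h_k>C_nh_{k-1}$. Set
\[
\ell_k\ =\ z_2-\xi_kz_1,\qquad H\ =\ h_0h_1\cdots h_m,\qquad d_k\ =\ H/h_k\quad(0\leq k\leq m)\ .
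\]
The forms $\ell_k$ are pairwise independent, and \eqref{eq:hyp} holds.

\smallskip
\noindent\emph{The degree.} With all of the above fixed, $N$ tends to infinity through integers with $\theta N\in\ZZ$. We write
\[
U\ =\ NH,\qquad L\ =\ Nd_0\ =\ \frac{U}{mR},\qquad \|a\|\ =\ \sum_{k=1}^mh_ka_k\quad(a\in\NN^m)\ .
\]
In this notation $H\cdot\wt(\sigma,b)=m|\sigma|+\|b\|$.

\subsection{The determinant}
Let $\lambda_k(t)$ be the sum of the terms of degree less than $\kappa h_k$ in the series $\ell_k(z(t))$, and put
\[
y_k\ =\ X_k-\lambda_k(t)\ .
\]
The index at the origin can be computed in the coordinates $(t,y)$, with the same weights as for $(z,u)$. Indeed, $t$ and $z$ are two systems of local parameters on $A$. The difference $y_k-u_k$ is a series in either of them of order at least $\kappa h_k$, so its terms have weight at least $\kappa mh_k/H\geq1/d_k$.

For large $N$, the space $H^0(Y,N\cH)$ is spanned by the sections $x^IX^a$, where $x^I$ is a monomial of degree $L$ in $x_0,x_1,\ldots$ and $\|a\|\leq U$. Consider the matrix with columns indexed by these pairs $(I,a)$, and rows indexed by the pairs $(\sigma,b)$ with $m|\sigma|+\|b\|<\theta U$. Its entries are the Taylor coefficients
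\begin{equation}\label{eq:entry}
[t^\sigma y^b]\ x(t)^I\prod_{k=1}^m\big(y_k+\lambda_k(t)\big)^{a_k}\ .
\end{equation}
Note that
\begin{equation}\label{eq:small}
L,\ |a|,\ |\sigma|\ \leq\ U/m\ .
\end{equation}
By Corollary~\ref{cor:rank}, the rank $M$ of this matrix satisfies
\begin{equation}\label{eq:M}
M\ \geq\ \frac{(\theta U)^n}{2\,n!\,m^2\,h_1\cdots h_m}\ .
\end{equation}
Also $M=O(U^n)$. Choose a nonzero $M\times M$ minor $\Delta$, and define $\beta\in[0,\theta]$ by
\[
\sum_{\text{rows }(\sigma,b)\text{ of }\Delta}\|b\|\ =\ \beta MU\ .
\]

\begin{proposition}\label{prop:lower}
We have $\log|\Delta|\geq-(1+2\kappa)(1-\beta)MU$.
\end{proposition}

\begin{proof}
Let $Q_k$ be the product of $q_k$ with the least common multiple of the positive integers less than $\kappa h_k$. Chebyshev's bound gives $|Q_k|\leq e^{(1+2\kappa)h_k}$, and \eqref{eq:logs} gives $Q_k\lambda_k\in\sO_K[t]$. The entry \eqref{eq:entry} vanishes unless $a_k\geq b_k$ for all $k$. In that case it becomes integral after multiplication by $\prod_kQ_k^{a_k-b_k}$.

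Let $s_k$ be the sum of the $a_k$ over the columns of $\Delta$, minus the sum of the $b_k$ over its rows. Since $\Delta\neq0$, every $s_k$ is nonnegative, and $\Delta\prod_kQ_k^{s_k}$ is a nonzero element of $\sO_K$. As $K$ is $\QQ$ or imaginary quadratic, this element has absolute value at least $1$. To finish, note that $\sum_kh_ks_k\leq(1-\beta)MU$.
\end{proof}

\section{Periodicity and the size of the determinant}

In this section we bound $\Delta$ from above, and deduce the results of the introduction. Only here do we use that $\omega$ is a period and that the $\xi_k$ are close to $\xi$.

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
As $N\to\infty$,
\[
\frac{\log|\Delta|}{MU}\ \leq\ -\nu(\phi-\beta)+\frac{B_2+\nu}{m}+o(1)\ .
\]
\end{proposition}

\begin{proof}
We express all rows of $\Delta$ in terms of one family of vectors, and show that few of these vectors make a significant contribution.

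\smallskip
\noindent\emph{Step 1: the errors.}
Put $\epsilon_k(t)=\lambda_k(t)-\ell(z(t))$. We claim that
\begin{equation}\label{eq:error}
|\epsilon_k(t)|\ \leq\ e^{-\nu h_k}\qquad\text{for }|t_1|,|t_2|\leq\rho\ .
\end{equation}
By \eqref{eq:polydisc}, $|\ell_k(z(t))|\leq1/4$ on the polydisc of radius $\rho_0$. So its homogeneous part of degree $d$ is at most $\frac14(\rho/\rho_0)^d$ in absolute value on the polydisc of radius $\rho$. Summing over $d\geq\kappa h_k$, and using $\rho/\rho_0=e^{-\nu/\kappa}\leq1/2$, we get $|\lambda_k-\ell_k|\leq\frac12e^{-\nu h_k}$. Moreover $|\ell_k-\ell|=|\xi-\xi_k||z_1|\leq\frac14e^{-\nu h_k}$. This proves the claim.

\smallskip
\noindent\emph{Step 2: Fourier expansion.}
For a column $(I,a)$ write
\[
\vartheta(z)^I\prod_{k=1}^m\big(\ell(z)+w_k\big)^{a_k}\ =\ \sum_{c\in\NN^m}F^{I,a}_c(z)\,w^c\ .
\]
Thus $F_c^{I,a}=\binom ac\vartheta^I\ell^{|a-c|}$ if $c\leq a$ coordinatewise, and $F_c^{I,a}=0$ otherwise. These functions are entire and invariant under translation by $\omega$. Hence they have locally uniformly convergent expansions
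\[
F^{I,a}_c\ =\ \sum_{j\in\ZZ}\ \sum_{l\geq0}f_{c,j,l}(I,a)\,e^{2\pi ij\zeta}\,\ell^{\,l}\ .
\]
We compute a coefficient by integrating over $|\ell|=1$ and over a horizontal unit segment at height $\operatorname{Im}\zeta=-j/(B_1L)$. By \eqref{eq:growth},
\begin{equation}\label{eq:fourier}
|f_{c,j,l}(I,a)|\ \leq\ 2^{|a|}\exp\Big(B_1L-(2\pi-1)\frac{j^2}{B_1L}\Big)\ .
\end{equation}
We regard $f_{c,j,l}$ as a vector in $\CC^M$, indexed by the columns of $\Delta$.

\smallskip
\noindent\emph{Step 3: expansion of the rows.}
We have $x^I=\vartheta_0^{-L}\vartheta^I$ and $y_k+\lambda_k=\ell+(y_k+\epsilon_k)$. Substituting $w_k=y_k+\epsilon_k(t)$, we find that the row $(\sigma,b)$ of $\Delta$ equals
\[
\sum_{c,j,l}g^{\sigma,b}_{c,j,l}\,f_{c,j,l},\qquad\text{where}\quad
g^{\sigma,b}_{c,j,l}\ =\ \binom cb\,[t^\sigma]\Big(\epsilon^{\,c-b}\,\vartheta_0^{-L}\,e^{2\pi ij\zeta}\,\ell^{\,l}\Big)
\]
for $c\geq b$, and $g^{\sigma,b}_{c,j,l}=0$ otherwise. These scalars do not depend on the column. Since $\ell$ vanishes at $t=0$, they are zero for $l>|\sigma|$. So we need only the triples with
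\[
\|c\|\leq U,\qquad j\in\ZZ,\qquad 0\leq l\leq U/m\ ,
\]
and from now on we consider only these.

Cauchy's inequality on the polydisc of radius $\rho$, with \eqref{eq:polydisc} and \eqref{eq:error}, gives
\[
|g^{\sigma,b}_{c,j,l}|\ \leq\ 2^{|c|}\,2^L\,\rho^{-|\sigma|}\,e^{|j|}\,e^{-\nu(\|c\|-\|b\|)}\ .
\]
We have $|c|\leq U/m$ and $|j|\leq B_1L+j^2/(B_1L)$. So \eqref{eq:small} and \eqref{eq:fourier} show that every coordinate of $g^{\sigma,b}_{c,j,l}f_{c,j,l}$ has absolute value at most
\begin{equation}\label{eq:term}
\exp\Big(\frac{B_2U}{m}+\nu\|b\|-\nu\|c\|-\frac{2j^2}{B_1L}\Big)\ .
\end{equation}

\smallskip
\noindent\emph{Step 4: counting.}
Call a triple $(c,j,l)$ \emph{significant} if $\|c\|\leq\phi U$ and $j^2\leq\nu B_1LU$. Every other triple satisfies
\begin{equation}\label{eq:insignificant}
\nu\|c\|+\frac{j^2}{B_1L}\ \geq\ \nu\phi U\ .
\end{equation}
Recall that $L=U/(mR)$. For large $N$, the number of significant triples is at most
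\[
\frac{2(\phi U)^m}{m!\,h_1\cdots h_m}\ \cdot\ 3U\sqrt{\frac{\nu B_1}{mR}}\ \cdot\ \frac{2U}{m}\ .
\]
By \eqref{eq:M} and the last condition in \eqref{eq:m}, this is at most $M/m$.

\smallskip
\noindent\emph{Step 5: conclusion.}
Expand $\Delta$ by multilinearity in the rows. The resulting series converges absolutely by \eqref{eq:term}, and its terms are indexed by the ways of assigning a triple to each row. A term vanishes if two rows receive the same triple. So in a nonzero term at least $(1-1/m)M$ rows receive a triple that is not significant. By \eqref{eq:term} and \eqref{eq:insignificant}, such a term has absolute value at most
\[
M!\,\exp\Big(\Big(\frac{B_2}{m}+\nu\beta-\nu\phi\Big(1-\frac1m\Big)\Big)MU\Big)\prod_{\text{rows}}e^{-j^2/(B_1L)}\ .
\]
The sum of the last product over all assignments is
\[
\Big(\sum_{c,j,l}e^{-j^2/(B_1L)}\Big)^M\ =\ e^{O(M\log U)}\ ,
\]
and likewise $M!=e^{O(M\log U)}$. Since $\phi<1$, the proposition follows.
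\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
If the conclusion fails, Propositions~\ref{prop:lower} and~\ref{prop:upper} give
\[
\nu(\phi-\beta)-(1+2\kappa)(1-\beta)\ \leq\ \frac{B_2+\nu}{m}+o(1)\ .
\]
The left-hand side is decreasing in $\beta$, because $\nu>1+2\kappa$. As $\beta\leq\theta$, it is at least the number $\varepsilon_0$ of \eqref{eq:gap}. For large $N$ this contradicts \eqref{eq:m}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
Choose an elliptic curve $E$ over $K$ with invariant $j(\tau)$, and a nonzero regular differential on it defined over $K$. Its period lattice has a basis $\omega_1,\omega_2$ with $\omega_2/\omega_1=\tau$. Apply Theorem~\ref{thm:surface} to $E\times E$, to the two pullbacks of the differential, and to the cycle with period $(\omega_1,\omega_2)$. This proves the first assertion.

For the second take $K=\QQ(i)$, and write $\operatorname{Re}\tau=a/2$ with $a\in\{0,1\}$. The number $\operatorname{Im}\tau$ is irrational, since $E$ has no complex multiplication. For integers $p,q$ we have
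\[
\Big|\operatorname{Im}\tau-\frac pq\Big|\ =\ \Big|\tau-\frac{aq+2ip}{2q}\Big|\ ,
\]
so the first assertion gives $\mu(\operatorname{Im}\tau)\leq4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In (1), the point $\tau=i\mathsf K'(k)/\mathsf K(k)$ has Legendre invariant $k^2$. So $j(\tau)$ is rational, and Theorem~\ref{thm:tau} applies with $K=\QQ(i)$. For (2), apply Theorem~\ref{thm:surface} over $\QQ$ to the product of the two curves. For (3), apply it to the Jacobian of $y^2=f(x)$, to the differentials $dx/y$ and $x\,dx/y$, and to the cycle lying over $[a,b]$.
\end{proof}

\begin{remark}\label{rem:four}
The exponent comes from the count in Step~4 of Proposition~\ref{prop:upper}. Up to powers of $m$, the jets have length $RL$ in each of the two directions of $A$. Periodicity reduces the number of significant coefficients in one direction from $RL$ to $R^{1/2}L$. We thus recover a factor $R^{1/2}$ out of the factor $R^2$ paid for in \eqref{eq:hyp}, and the ratio of these exponents is $1/4$. To reach Conjecture~\ref{conj:two} in this way one would have to recover a factor $R$, and we do not know how to do so.
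\end{remark}

\end{document}
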